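\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\conv}{conv}

\title{Majorization and all-norm load balancing with constant recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Jobs that may run only on prescribed subsets of machines can always be assigned so that the load vector is within a factor $2$ of optimal in every $\ell^p$-norm at once.
We ask whether an assignment of this quality can be maintained when the jobs arrive online and may be moved only a constant number of times on average.
The best known factor was $8$, and it applied to jobs of equal size only.
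We give a deterministic algorithm with constant amortized recourse that attains the factor $2+\varepsilon$ simultaneously for all monotone symmetric norms, for arbitrary job sizes and arbitrary reassignment costs.
For jobs of equal size it attains the factor $2$ exactly.
No smaller factor is possible with constant recourse.
Both bounds follow from a majorization inequality, which compares the loads with the fractional load vector that minimizes all symmetric convex functionals.
\end{abstract}

\section{Introduction}\label{sec:intro}
Divisible jobs can be distributed over machines in a way that is optimal for a whole class of objectives at once.
Suppose that there are $m$ machines and $t$ jobs, and that job $j$ has size $w_j$ and may be split among the machines in a set $N_j$. The possible load vectors form the base polyhedron
\begin{equation}\label{eq:base}
 B=\sum_{j=1}^t w_j \conv\{e_i : i\in N_j\},
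\end{equation}
and one element $\alpha\in B$ minimizes
$$ \sum_{i=1}^m \varphi(x_i) $$
over $B$ for \emph{every} convex function $\varphi$, see \cite{Fuj,Tam}.
For indivisible jobs different objectives can have different minimizers. Azar, Epstein, Richter and Woeginger \cite{AERW} showed, however, that a single assignment is always within a factor $2$ of optimal in all $\ell^p$-norms.

If the jobs arrive one by one and must be assigned irrevocably, a factor of order $\log m$ is lost already for the maximum load \cite{ANR}. Simultaneous guarantees for irrevocable decisions are studied in \cite{GMP,BDK}.
The logarithmic loss can be avoided by allowing \emph{recourse}, that is, by moving jobs that have already been assigned.
For jobs of equal size, Gupta, Kumar and Stein \cite{GKS} keep the maximum load within a constant factor of optimal using $O(1)$ moves per job on average. Bernstein, Kopelowitz, Pettie, Porat and Stein \cite{BKPPS} obtain the factor $8$ for all $\ell^p$-norms simultaneously, again with $O(1)$ moves per job. Bernstein, Holm and Rotenberg \cite[Sec.~6.3]{BHR} keep the load of machine $i$ at most $\lceil(1+\varepsilon)\alpha_i\rceil$, but their bound is $O(\varepsilon^{-1}\log t)$ moves per job.

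For jobs of different sizes the results we are aware of concern the maximum load alone. With constant recourse the factor $O(\log\log mt)$ was obtained in \cite{GKS} and extended to general reassignment costs in \cite{BEM}. Krishnaswamy, Li and Suriyanarayana \cite{KLS}, who treat the more general model of unrelated machines, achieve the factor $O(\log\log t/\log\log\log t)$ with constant recourse by a randomized algorithm, and the factor $2+\varepsilon$ with $O_\varepsilon(\log t)$ recourse.
These results leave open whether the offline all-norm guarantee can be maintained with constant recourse. For jobs of different sizes they leave open whether any constant factor can.

In this article we answer both questions affirmatively. Moving job $j$ may have an arbitrary cost $r_j>0$. We write $T_n(x)$ for the sum of the $n$ largest entries of a vector $x$.

Our first result, Theorem \ref{thm:loads}, concerns the load vector $L$ of a deterministic online algorithm with a parameter $\varepsilon$. After each arrival it satisfies
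\begin{equation}\label{eq:main}
 T_n(L)\le (1+6\varepsilon)\,T_n(\alpha)+(1+2\varepsilon)\,T_n(w),\qquad n=1,\dots,m.
\end{equation}
Thus, up to a factor close to one, $L$ is weakly majorized by the fractional optimum plus one job per machine.
Next, we show in Theorem \ref{thm:recourse} that the total cost of all moves is at most a constant, depending only on $\varepsilon$, times $\sum_j r_j$. The choice $r_j=1$ counts the moves, while $r_j=w_j$ measures the migrated volume.

Finally, we compare $L$ with the best integral assignments. The outcome is the following.
\begin{itemize}
 \item For arbitrary sizes the algorithm is within a factor $2+8\varepsilon$ of optimal in all monotone symmetric norms at once, see Theorem \ref{thm:ratio}.
 \item For equal sizes and $\varepsilon=1/30$ the factor is $2$, see Theorem \ref{thm:unit}.
 \item A factor below $2$ requires logarithmic recourse. This is a consequence of \cite{GKKV}, which we recall in Proposition \ref{prop:lower}.
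\end{itemize}

The algorithm is an ascending auction in the sense of Bertsekas \cite{Ber}. The use of monotone heights to bound recourse comes from \cite{GKS,KLS}, and the allowance of one extra job per machine from \cite{LST}. One of our steps resembles the gap heuristic for push-relabel algorithms \cite{CG}.
The difficulty specific to the all-norm problem is that the machines need different capacities, which grow at different times. A bound on the heights present at any one moment does not control the total height accumulated by all the machines that pass through a given capacity. We deal with this by letting some machines move on to the next capacity early. How many may do so at a given height is determined by how many have already left at a slightly greater height. This rule bounds the accumulated height, and it affects too few machines to disturb the sums $T_n$.

The remaining sections are arranged as follows. Section \ref{sec:setting} fixes the model and recalls some facts on majorization. The algorithm is described in Section \ref{sec:algorithm}. Its loads and its recourse are estimated in Sections \ref{sec:loads} and \ref{sec:recourse}, respectively. Section \ref{sec:comparison} contains the comparison with optimal assignments.

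\section{Load vectors and majorization}\label{sec:setting}
Let $M=\{1,\dots,m\}$ be the set of machines. Job $j$ arrives in round $j=1,2,\dots$ and reveals a nonempty set $N_j\subset M$, a size $w_j>0$ and a reassignment cost $r_j>0$.

\begin{definition}
An \emph{assignment} of the jobs $1,\dots,t$ maps each job $j$ to a machine in $N_j$. The \emph{load} of a machine is the total size of the jobs mapped to it. An online algorithm outputs an assignment at the end of each round. Its \emph{recourse} up to round $t$ is the sum of $r_j$ over all pairs $j<s\le t$ such that job $j$ has different machines after rounds $s-1$ and $s$.
\end{definition}

When the round $t$ is understood we write $w=(w_1,\dots,w_t)$. In the expression $T_n(x)$ the vector $x$ is padded with zeros if necessary, and $T_0(x)=0$. For nonnegative $x$ the sequence $n\mapsto T_n(x)$ is nondecreasing and concave.

We use the following classical fact, see \cite[Chap.~4]{MOA}. If $x,y\in\mathbb{R}^m$ are nonnegative and $T_n(x)\le T_n(y)$ for all $n$, then
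\begin{equation}\label{eq:weak}
 \|x\|\le\|y\| \qquad\text{and}\qquad \sum_{i\in M}\varphi(x_i)\le\sum_{i\in M}\varphi(y_i)
\end{equation}
for every monotone symmetric norm and every convex nondecreasing $\varphi$.

The polytope $B$ in \eqref{eq:base} has a least majorized element $\alpha$, that is, $T_n(\alpha)\le T_n(x)$ for all $x\in B$ and all $n$, see \cite{Fuj,Tam}. For $S\subset M$ put
$$ v(S)=\sum_{j\le t:\ N_j\subset S} w_j . $$

\begin{lemma}\label{lem:benchmarks}
\leavevmode
\begin{enumerate}
 \item $v(S)\le T_{|S|}(\alpha)$ for every $S\subset M$.
 \item The load vector $L^*$ of any assignment satisfies $T_n(\alpha)\le T_n(L^*)$ and $T_n(w)\le T_n(L^*)$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
A job with $N_j\subset S$ contributes its whole size to $\sum_{i\in S}\alpha_i$, which gives item 1. For item 2, note that $L^*\in B$ and that the $n$ largest jobs occupy at most $n$ machines.
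\end{proof}

\section{The algorithm}\label{sec:algorithm}
Fix $0<\varepsilon\le 1/9$ and set
\begin{equation*}
 \tau_k=(1+\varepsilon)^k\quad(k\in\mathbb{Z}),\qquad C=\frac3\varepsilon,\qquad \eta=\varepsilon^2,\qquad \delta=\frac{\eta}{C},\qquad
 D=\Big\lceil \log_{1+\varepsilon}\frac{12}{\varepsilon^3}\Big\rceil .
\end{equation*}
For a job $j$ let $h_j=r_j/w_j$, and let $f_j$ be the integer determined by
\begin{equation}\label{eq:floor}
 \tau_{f_j-1}<\varepsilon w_j\le\tau_{f_j}.
\end{equation}

\subsection{Prices and promotions}
A \emph{price} is a pair consisting of a \emph{level} in $\mathbb{Z}\cup\{-\infty\}$ and a \emph{height} in $[0,\infty)$. Prices are ordered lexicographically. Machine $i$ has a price $\pi_i=(k_i,y_i)$, initially $(-\infty,0)$. We put
$$ S_k=\{i\in M: k_i>k\}. $$
To \emph{promote} a machine of level $k$ means to change its price to $(k+1,0)$. If machine $i$ has level $k$, then $y_i^k$ denotes its current height. If it has been promoted from level $k$, then $y_i^k$ denotes its height just before that promotion. For each $k$ the algorithm keeps a set $P_k\subset S_k$ of \emph{pending} machines, initially empty.

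At any moment a job that has arrived is \emph{waiting}, \emph{seated} on a machine, or \emph{retired}. A seated job $j$ carries a price $q_j$, fixed when it was seated, and a \emph{patience} in $[0,h_j]$. It is \emph{light} if its machine $i$ satisfies $f_j\le k_i$. Let $\Lambda_i$ be the total size of the jobs seated on $i$. A machine of finite level is \emph{full} if $\Lambda_i\ge\tau_{k_i}$. It is \emph{overloaded} if $\Lambda_i$ exceeds $\tau_{k_i}$ by more than the size of its largest seated job.

\begin{definition}\label{def:closed}
For $k\in\mathbb{Z}$ and $A\subset M$ let $b_k(A)$ be the total size of the jobs $j$ that are seated on a machine of $A$ and satisfy
$$ f_j\le k\qquad\text{and}\qquad N_j\not\subset A\cup S_k. $$
A nonempty set $A$ is \emph{nearly closed at level $k$} if each of its members either belongs to $P_k$ or is a full machine of level $k$, and
$$ b_k(A)\le\eta\tau_k|A|. $$
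\end{definition}

\begin{definition}\label{def:exit}
For $k,a\in\mathbb{Z}$ let $P_k(a)=\{i\in P_k: y_i^k=2^a\}$, and let $Q_k(a)$ be the set of machines that have been promoted from level $k$ with $2^a<y_i^k\le 2^{a+1}$. The height $2^a$ is an \emph{exit} of level $k$ if
$$ |P_k(a)|+1\le\delta\,|Q_k(a)|. $$
\end{definition}
At any moment there are only finitely many exits.

A round begins by declaring the new job waiting. The algorithm then repeats the first applicable step of the following list until none applies. Ties are broken by any fixed rule.
\begin{enumerate}
 \item If some set $A$ is nearly closed at some level $k$, promote its members of level $k$ and remove its other members from $P_k$.
 \item If a machine $i$ is overloaded, let $k=k_i$ and do the following.
 \begin{enumerate}
  \item If $y_i$ is an exit of level $k$, promote $i$ and add it to $P_k$.
  \item Otherwise, if a job seated on $i$ has patience zero, \emph{evict} one such job, that is, declare it waiting.
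  \item Otherwise increase $y_i$, and decrease the patience of every light job on $i$ by the same amount, until (a) or (b) applies.
 \end{enumerate}
 \item If a job $j$ is waiting, compute its \emph{offer}
 $$ q=\min_{i\in N_j}\max\{\pi_i,(f_j,0)\}. $$
 Let $d_j$ denote the level of the first offer ever computed for $j$. If the level of $q$ is at least $d_j+D$, retire $j$. Otherwise seat $j$ on a machine $i$ attaining the minimum, with $q_j=q$ and patience $h_j$. If this machine has level $-\infty$, change its price to $(f_j,0)$.
\end{enumerate}
Step 2(c) is well defined. Indeed, if $i$ had no light job, then $\{i\}$ would be nearly closed and step 1 would apply. That each round ends after finitely many steps is part of Theorem \ref{thm:recourse}.

The output of a round assigns each seated job to the machine on which it is seated, and each retired job to its home, which is defined as follows.
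\begin{definition}\label{def:home}
Let $s$ be the first round in which an offer for job $j$ has level greater than $d_j$. If $s>j$, the \emph{home} of $j$ is the machine on which it was seated at the beginning of round $s$. If $s=j$, it is the machine on which $j$ was seated first.
\end{definition}

\begin{remark}
The number $\tau_{k_i}$ serves as the capacity of machine $i$. Step 1 raises capacities when few of the relevant jobs have anywhere else to go. Step 2(a) raises a capacity without such a justification, and the machine stays pending until step 1 supplies one. The bound $f_j$ and the retirement rule confine each job to a bounded number of levels.
\end{remark}

\subsection{Basic properties}
The following statements hold between any two steps.
\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
 \item The prices of the machines never decrease, and at most one machine is overloaded.
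 \item A machine of finite level satisfies $\Lambda_i\ge\tau_{k_i-1}$. A machine of positive height is full.
 \item Let $k\ge k_i$. The jobs seated on $i$ with $f_j\le k$ have total size at most $C\tau_k$, and at most $(1+1/\varepsilon)\tau_k$ if $i$ is not overloaded.
 \item If $j$ is seated on $i$, then $\pi_i\le q_j$ held immediately after it was seated there, and
 $$ (f_j,0)\le q_j\le\max\{\pi_{i'},(f_j,0)\}\qquad\text{for all } i'\in N_j. $$
 \item For every $k$, the jobs seated on $i$ whose price $q_j$ has level at most $k$ have total size at most $C\tau_k$. If there is such a job and $k_i>k$, then $i$ was promoted from level $k$, and the job has been seated on $i$ since before that promotion.
\end{enumerate}
\end{lemma}
\begin{proof}
\leavevmode
\begin{enumerate}
 \item No step lowers a price. Only step 3 can make a machine overloaded, and it is executed only when no machine is overloaded.
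 \item When a machine receives its first job the inequality follows from \eqref{eq:floor}. It is preserved by promotions, because only full machines are promoted. The quantity $\Lambda_i$ decreases only by an eviction from an overloaded machine, and this leaves the machine full. Finally, a height increases only on an overloaded machine, which then stays full until its next promotion.
 \item By \eqref{eq:floor} each job in question has size at most $\tau_k/\varepsilon$. If $i$ is not overloaded, its jobs other than the largest have total size at most $\tau_k$. If $i$ is overloaded, it became so by receiving one job and has received none since. The total is therefore at most $(1+2/\varepsilon)\tau_k\le C\tau_k$.
 \item This follows from the definition of the offer and item 1.
 \item By item 4 these jobs satisfy $f_j\le k$, and $i$ had a finite level at most $k$ immediately after each of them was seated. If $k_i\le k$, apply item 3. Otherwise apply it just before the promotion of $i$ from level $k$, when all these jobs were already on $i$. \qedhere
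\end{enumerate}
\end{proof}

\section{The loads}\label{sec:loads}
We begin by showing that few of the jobs seated on $S_k$ could be moved out of it, if jobs with $f_j>k$ are disregarded.

\begin{lemma}\label{lem:boundary}
For every $k$ we have $b_k(S_k)\le 2\eta\tau_k|S_k|$.
\end{lemma}
\begin{proof}
Call a job \emph{loose} if it is counted in $b_k(S_k)$. A loose job has $f_j\le k$ and an admissible machine of level at most $k$. By item 4 of Lemma \ref{lem:basic} its price has level at most $k$. By item 5 its machine was promoted from level $k$, and the job has been there since before the promotion.

The machines promoted from level $k$ are partitioned into $P_k$ and the sets $A$ to which step 1 has been applied at level $k$. Consider such a set $A$. A job that is now loose and seated on $A$ was on the same machine when step 1 was applied to $A$. It was then counted in $b_k(A)$, because the set $A\cup S_k$ of that moment is contained in the present $S_k$. Hence the loose jobs on $A$ have total size at most $\eta\tau_k|A|$.

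The inequality $|P_k(a)|\le\delta|Q_k(a)|$ holds whenever a machine has just been added to $P_k(a)$. It persists, since $Q_k(a)$ only grows. The sets $Q_k(a)$ are disjoint subsets of $S_k$, and every pending machine lies in some $P_k(a)$. Thus $|P_k|\le\delta|S_k|$. By item 5 of Lemma \ref{lem:basic} the loose jobs on $P_k$ have total size at most $C\tau_k\delta|S_k|=\eta\tau_k|S_k|$. Adding the two contributions gives the claim.
\end{proof}

Define the capacity vector $c$ by $c_i=\tau_{k_i}$, with $c_i=0$ if $k_i=-\infty$.

\begin{proposition}\label{prop:capacities}
For $n=0,\dots,m$ we have
\begin{equation}\label{eq:capacities}
 (1-3\varepsilon)\,T_n(c)\le T_n(\alpha)+\varepsilon\, T_n(w).
\end{equation}
\end{proposition}
\begin{proof}
Assume first that $n=|S_k|$ for some $k$, so that $T_n(c)=\sum_{i\in S_k}c_i$. We estimate $\tau_{k_i-1}$ for each $i\in S_k$.

If a job with $f_j\ge k_i$ is seated on $i$, then $\tau_{k_i-1}<\varepsilon w_j$ by \eqref{eq:floor}. Machines of this kind contribute at most $\varepsilon T_n(w)$ in total.

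For the other machines we use $\tau_{k_i-1}\le\Lambda_i$. Let $j$ be seated on such a machine $i$ and put $l=\max\{k,f_j\}$. Then $i\in S_l$. Either $N_j\subset S_l\subset S_k$, and $j$ is counted in $v(S_k)$, or $j$ is counted in $b_l(S_l)$. Consequently
$$ \frac{T_n(c)}{1+\varepsilon}=\sum_{i\in S_k}\tau_{k_i-1}\le\varepsilon T_n(w)+v(S_k)+\sum_{l\ge k}b_l(S_l). $$
By Lemma \ref{lem:boundary} and the identity $\sum_{l<k_i}\tau_l=c_i/\varepsilon$, the last sum is at most
$$ 2\eta\sum_{i\in S_k}\sum_{l<k_i}\tau_l=2\varepsilon\,T_n(c). $$
Since $v(S_k)\le T_n(\alpha)$ and $1/(1+\varepsilon)\ge1-\varepsilon$, we obtain \eqref{eq:capacities}.

The numbers $|S_k|$ include $0$. The left side of \eqref{eq:capacities} is affine in $n$ between consecutive numbers of this form and constant beyond the largest one. The right side is concave and nondecreasing. The inequality therefore holds for all $n$.
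\end{proof}

It remains to account for the retired jobs.

\begin{lemma}\label{lem:home}
The retired jobs with home $i$ have total size at most $\varepsilon c_i$.
\end{lemma}
\begin{proof}
Fix $k$, and consider a retired job $j$ with home $i$ and $d_j=k$. Note that $f_j\le k$. Let $s$ be the round in Definition \ref{def:home}. The offers for $j$ are nondecreasing, so the seating which determines its home had a price of level $k$. At that time $i$ had level at most $k$. In round $s$ an offer has level greater than $k$, and so by then has every machine of $N_j$. Hence $i$ was promoted from level $k$ in a round $s_0\le s$, which depends only on $i$ and $k$.

If $s_0<s$, then $j$ was seated on $i$ before this promotion and stayed there until the beginning of round $s$. All jobs of this kind were on $i$ at the promotion, so their total size is at most $C\tau_k$.

If $s_0=s$, then either $j=s_0$, or $j$ was seated on $i$ at the beginning of round $s_0$. At that moment $i$ was not overloaded and had level at most $k$. By \eqref{eq:floor} and item 3 of Lemma \ref{lem:basic}, the jobs of this kind have total size at most $(1+2/\varepsilon)\tau_k\le C\tau_k$.

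When $j$ retires, all machines in $N_j$ have level at least $k+D$. Thus only values $k\le k_i-D$ occur, and the total size is at most
$$ \sum_{k\le k_i-D}2C\tau_k\le\frac{4C}{\varepsilon}(1+\varepsilon)^{-D}c_i\le\varepsilon c_i. $$
\end{proof}

\begin{theorem}\label{thm:loads}
The load vector $L$ output at the end of any round satisfies
$$ T_n(L)\le(1+6\varepsilon)\,T_n(\alpha)+(1+2\varepsilon)\,T_n(w),\qquad n=1,\dots,m. $$
\end{theorem}
\begin{proof}
At the end of a round no machine is overloaded. By Lemma \ref{lem:home}, the load $L_i$ exceeds $(1+\varepsilon)c_i$ by at most the size of one job seated on $i$. Therefore
$$ T_n(L)\le(1+\varepsilon)T_n(c)+T_n(w). $$
Now apply Proposition \ref{prop:capacities} and use that $(1+\varepsilon)/(1-3\varepsilon)\le1+6\varepsilon\le2$ for $\varepsilon\le1/9$.
\end{proof}

\section{The recourse}\label{sec:recourse}
A job is evicted only after its patience has been used up, and patience is used up only while heights increase. We therefore estimate the total increase of the heights.

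Throughout this section we fix a finite initial sequence of steps, in which the jobs $1,\dots,t$ occur. We also fix a level $k$ and put
$$ J_k=\{j: k-2D<d_j\le k\},\qquad R_k=\sum_{j\in J_k}r_j,\qquad V(s)=\sum_{j\in J_k:\ h_j>s}w_j. $$
The function $V$ is nonincreasing, and
\begin{equation}\label{eq:Rk}
 \int_0^\infty V(s)\,ds=R_k,\qquad \sum_{k\in\mathbb{Z}}R_k\le 2D\sum_{j\le t}r_j.
\end{equation}
A seated job whose price has level in $(k-D,k]$ belongs to $J_k$, because that level lies in $[d_j,d_j+D)$.

\subsection{Heights present at the same time}
Call the state between two steps \emph{settled} if step 1 does not apply to it. Step 2(c) starts from a settled state. It also ends in one, since Definition \ref{def:closed} involves neither heights nor patience. For $\theta>0$ let
$$ A_\theta=\{i: k_i=k\text{ or }i\in P_k\}\cap\{i:y_i^k\ge\theta\}, $$
and let $\mu_a$ be the maximum of $|A_{2^a}|$ over all settled states that occur. For different $a$ this maximum may be attained at different times.

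\begin{lemma}\label{lem:profile}
We have
$$ \sum_{a\in\mathbb{Z}}2^a\mu_a\le\frac{128\,C R_k}{\eta^2\tau_k}. $$
\end{lemma}
\begin{proof}
Consider a settled state. The members of $A_\theta$ of level $k$ have positive height and are therefore full. Since $A_\theta$ is not nearly closed,
\begin{equation}\label{eq:notclosed}
 b_k(A_\theta)\ge\eta\tau_k|A_\theta|\qquad\text{for all }\theta>0.
\end{equation}

Let $j$ be a job that is seated on $i$ and counted in $b_k(A_\theta)$. It has an admissible machine outside $A_\theta\cup S_k$, whose price is less than $(k,\theta)$. Also $(f_j,0)<(k,\theta)$. Item 4 of Lemma \ref{lem:basic} gives $q_j<(k,\theta)$. Let $z_j$ be the height of $q_j$ if $q_j$ has level $k$, and let $z_j=0$ otherwise. Then
$$ z_j<\theta\le y_i^k. $$
When $j$ was seated, the price of $i$ was at most $q_j\le(k,z_j)$. Thus $j$ was on $i$, and was light, during the whole rise of $i$ from $(k,z_j)$ to $(k,y_i^k)$. It follows that $y_i^k-z_j\le h_j$. In other words, the values of $\theta$ for which $j$ is counted in $b_k(A_\theta)$ lie in an interval of length at most $h_j$.

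Let $s>0$. We divide the jobs counted in $b_k(A_\theta)$ into three groups. Those whose price has level at most $k-D$ have total size at most
$$ C\tau_{k-D}|A_\theta|\le\tfrac12\eta\tau_k|A_\theta|, $$
by item 5 of Lemma \ref{lem:basic}. The others belong to $J_k$, and those among them with $h_j>s$ have total size at most $V(s)$. Each job in the third group is counted for a set of values $\theta$ of measure at most $s$. The jobs that are counted for some $\theta\ge2^{a-1}$ are seated on $A_{2^{a-1}}$ and, again by item 5, have total size at most $C\tau_k|A_{2^{a-1}}|$.

Subtracting the first group from \eqref{eq:notclosed} and integrating over $[2^{a-1},2^a]$ yields
$$ 2^{a-1}\cdot\tfrac12\eta\tau_k|A_{2^a}|\le 2^{a-1}V(s)+s\,C\tau_k|A_{2^{a-1}}|. $$
Choose $s=s_a=2^a\eta/(16C)$ and take the maximum over all settled states. This gives
\begin{equation}\label{eq:recursion}
 \mu_a\le\frac14\mu_{a-1}+\frac{2V(s_a)}{\eta\tau_k}.
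\end{equation}
The sum $X=\sum_a2^a\mu_a$ is finite, as $\mu_a\le m$ for all $a$ and $\mu_a=0$ for large $a$. Moreover, $s_a-s_{a-1}=s_a/2$ and \eqref{eq:Rk} imply $\sum_a s_aV(s_a)\le2R_k$. Multiplying \eqref{eq:recursion} by $2^a$ and summing, we get
$$ X\le\frac X2+\frac{2}{\eta\tau_k}\cdot\frac{16C}{\eta}\cdot2R_k, $$
which is the assertion.
\end{proof}

\subsection{Heights accumulated over time}
Lemma \ref{lem:profile} does not count the machines already removed by step 1. The exits make it possible to count them too. Let $\nu_a$ be the number of machines that have had level $k$ and satisfy $2^a<y_i^k\le2^{a+1}$ at the end of our sequence of steps.

\begin{lemma}\label{lem:exits}
For every $a\in\mathbb{Z}$ we have $\nu_a\le2\mu_a/\delta$.
\end{lemma}
\begin{proof}
We may assume $\nu_a>0$. Consider the last step 2(c) in which a machine of level $k$ rises from a height at most $2^a$ to a greater height than $2^a$. All sets below refer to the settled state after this step.

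The height $2^a$ is not an exit, since otherwise the machine would not have passed it. The set $A_{2^a}$ contains $P_k(a)$ as well as the machine that has just risen. Hence
$$ \delta|Q_k(a)|<|P_k(a)|+1\le\mu_a. $$
By the choice of the step, every machine counted in $\nu_a$ already satisfies $y_i^k>2^a$. If it has left level $k$ it belongs to $Q_k(a)$, and otherwise it belongs to $A_{2^a}$. Thus $\nu_a\le\mu_a/\delta+\mu_a\le2\mu_a/\delta$.
\end{proof}

\begin{theorem}\label{thm:recourse}
Every round ends after finitely many steps. The recourse up to round $t$ is at most
$$ \frac{1024\,C^3D}{\eta^3}\sum_{j\le t}r_j=O\Big(\varepsilon^{-10}\log\frac1\varepsilon\Big)\sum_{j\le t}r_j. $$
\end{theorem}
\begin{proof}
By Lemmas \ref{lem:profile} and \ref{lem:exits} the total increase of heights at level $k$ is at most
$$ \sum_a2^{a+1}\nu_a\le\frac4\delta\sum_a2^a\mu_a\le\frac{512\,C^2R_k}{\eta^3\tau_k}. $$
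Weight the patience lost by job $j$ with the factor $w_j$. By item 3 of Lemma \ref{lem:basic}, a unit increase of a height at level $k$ causes a weighted loss of at most $C\tau_k$. Between a seating of $j$ and the following eviction the weighted loss of $j$ equals $w_jh_j=r_j$. Summing over $k$ and using \eqref{eq:Rk}, we find
\begin{equation}\label{eq:evictions}
 \sum_{j\le t}r_j\cdot(\text{number of evictions of }j)\le\frac{1024\,C^3D}{\eta^3}\sum_{j\le t}r_j.
\end{equation}

This holds for every finite initial sequence of steps in the first $t$ rounds. Since all $r_j$ are positive, steps 2(b) and 3 occur only finitely often in these rounds. A finite level $k_i$ is at least $\min_{j\le t} f_j$ and satisfies $\tau_{k_i-1}\le\sum_{j\le t}w_j$, so there are finitely many promotions. This bounds the number of steps 2(a). It also bounds the number of steps 1, each of which promotes a machine or removes one that step 2(a) has put into some $P_k$. Every step 2(c) is followed by a step 2(a) or 2(b). Hence all rounds terminate.

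Finally, the machine of a job can change from one output to the next only if the job is evicted in between. The bound on the recourse therefore follows from \eqref{eq:evictions}.
\end{proof}

\begin{remark}
For fixed $\varepsilon$, rational sizes and $r_j=1$ the proof shows that the number of steps is polynomial in the length of the input. Step 1 can be carried out by submodular minimization. Indeed, a job $j$ on machine $i$ with $f_j\le k$ contributes
$$ w_j\big(\mathbf{1}[i\in A]-\mathbf{1}[\{i\}\cup(N_j\setminus S_k)\subset A]\big) $$
to $b_k(A)$, so that $A\mapsto b_k(A)-\eta\tau_k|A|$ is submodular. The algorithm never computes $\alpha$, and it needs no advance information about the jobs.
\end{remark}

\section{Comparison with optimal assignments}\label{sec:comparison}
We now turn \eqref{eq:main} into competitive ratios and then show that the factor $2$ cannot be lowered. In this section $L$ is the load vector of the algorithm after some round, and $L^*$ is the load vector of an arbitrary assignment of the same jobs. In particular, $L^*$ may be chosen separately for each objective.

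\subsection{Simultaneous competitive ratios}
\begin{theorem}\label{thm:ratio}
For arbitrary sizes and reassignment costs,
$$ \|L\|\le(2+8\varepsilon)\|L^*\|\qquad\text{and}\qquad\sum_{i\in M}\varphi(L_i)\le\sum_{i\in M}\varphi\big((2+8\varepsilon)L^*_i\big) $$
for every monotone symmetric norm and every convex nondecreasing $\varphi$.
\end{theorem}
\begin{proof}
Theorem \ref{thm:loads} and Lemma \ref{lem:benchmarks} give $T_n(L)\le(2+8\varepsilon)T_n(L^*)$ for all $n$. Apply \eqref{eq:weak}.
\end{proof}

For jobs of equal size the term $8\varepsilon$ can be removed by using that the loads are integers.

\begin{theorem}\label{thm:unit}
Let $w_j=1$ for all $j$ and let $\varepsilon=1/30$. Then $T_n(L)\le2T_n(L^*)$ for all $n$. Hence Theorem \ref{thm:ratio} holds with the factor $2$, and the recourse is $O(\sum_j r_j)$.
\end{theorem}
\begin{proof}
If $L^*$ has at most $n$ nonzero entries, then $T_n(L^*)$ is the number of jobs and the claim is clear. So assume that the $n$ largest entries of $L^*$ are at least $1$. Put
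$$ n'=\min\{n,\,|\{i:L_i\ge3\}|\},\qquad X=T_{n'}(L)-2n',\qquad E=T_{n'}(L^*)-n'. $$
Then $X\ge n'$, $T_n(L)\le2n+X$ and $T_n(L^*)\ge n+E$. Theorem \ref{thm:loads} gives
$$ X+2n'\le\tfrac65(E+2n'), $$
which is also true if $n'=0$. Therefore $X\le\frac65E+\frac25n'\le\frac65E+\frac25X$, that is, $X\le2E$. We conclude that $T_n(L)\le2(n+E)\le2T_n(L^*)$.
\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}
 \item The factor $2$ is caused by large jobs only. If no job exceeds $\varepsilon$ times the average machine load, then $T_n(w)\le\varepsilon T_n(\alpha)$. In this case \eqref{eq:main} gives $\|L\|\le(1+8\varepsilon)\|\alpha\|$ for all monotone symmetric norms.
 \item If every $N_j$ has two elements, an assignment is an orientation of a graph whose edges arrive online. Theorem \ref{thm:unit} then keeps the in-degree sequence within a factor $2$ of optimal in all these norms, with $O(1)$ edge reversals per insertion on average.
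\end{enumerate}
\end{remark}

\subsection{Optimality of the factor two}
The next statement is the lower bound of Grove, Kao, Krishnan and Vitter \cite{GKKV} for online matching. We give the short argument for the reader's convenience.

\begin{proposition}\label{prop:lower}
Let $m$ be a power of two. Every deterministic algorithm that keeps the maximum load below twice the optimum makes at least $m(\log_2m-2)/4$ moves on some sequence of $m-1$ jobs of size one.
\end{proposition}
\begin{proof}
Regard a job with two admissible machines as an edge. At the beginning of stage $s=0,\dots,\log_2m-1$ the edges form disjoint paths with $2^s$ machines each. Such edges can be assigned to distinct machines, so the algorithm has at most one job on each machine. Each path then contains exactly one idle machine, whose position determines the assignment on that path.

Pair up the paths and treat the pairs in turn. In each path of a pair choose an end at distance at least $(2^s-1)/2$ from the idle machine, and release the edge joining the two chosen ends. The new job must take one of these ends, which forces at least $(2^s-1)/2$ moves. There are $m/2^{s+1}$ pairs, so the total number of moves is at least
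$$ \frac m4\sum_{s=0}^{\log_2m-1}(1-2^{-s})\ge\frac m4(\log_2m-2). $$
\end{proof}

\section{Conclusion}
We have shown that a single assignment which is nearly optimal for all monotone symmetric norms can be maintained under job arrivals with constant amortized recourse. For jobs of equal size the best factor achievable by a deterministic algorithm is exactly $2$. For arbitrary sizes and reassignment costs the infimum of the achievable factors is also $2$, which matches the offline guarantee of \cite{AERW}.

We have not tried to optimize the dependence of the recourse on $\varepsilon$. Moreover, \eqref{eq:main} compares sums of largest loads and not individual machines, and the early promotions depend on this freedom. Our results do not decide whether the machine-by-machine bound $L_i\le\lceil(1+\varepsilon)\alpha_i\rceil$ of \cite{BHR} can be maintained with constant amortized recourse.

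\end{document}
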